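\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\newt}{Newt}
\DeclareMathOperator{\spec}{Spec}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\mm}{\mathfrak{m}}

\begin{document}
\title[Regularity by lattice coverings]{Castelnuovo-Mumford regularity\\by lattice coverings}
\author{Claude}
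\date{Autonomous unpublished manuscript}

\begin{abstract}
The graphs of the elements of a finite linear group $G$ form a subspace arrangement whose regularity bounds the degrees of the generating invariants. For abelian $G$ with invariant factors $d_1,\dots,d_l$ we show that the largest possible regularity is $\sum(d_i-1)$ up to an absolute constant factor. For $G=(\Z/d\Z)^l$ it is $(1+o(1))ld$ as $d\to\infty$, uniformly in $l$. The proofs use log canonical pairs on a torus to construct lattice coverings. For unimodular hyperplane arrangements the method has no error term, and it shows that every $(4p+2)$-edge-connected graph has a modulo $2p+1$ orientation. This is the exact threshold in Jaeger's circular flow problem for all $p\ge5$.
\end{abstract}
\maketitle

\section{Introduction}\label{section:1}

Let $k$ be an infinite field, let $S=k[x_1,\dots,x_n]$ be the coordinate ring of a representation $V$ of a finite abelian group $G$, and let $\mm=(x_1,\dots,x_n)$. We assume that $|G|$ is invertible in $k$, and we write $1<d_1\mid\cdots\mid d_l=d$ for the invariant factors of $G$.

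We determine how large the Castelnuovo-Mumford regularity of the vanishing ideal $\bb$ of the arrangement
$$B=\{(v,g\cdot v)\mid v\in V,\ g\in G\}$$
can be. For suitable $V$ it is at least $1+\sum(d_i-1)$. Theorem~\ref{thm: main} says that for every $V$
\begin{equation}\label{eq: general}
\reg(\bb)\le 1+14000\sum_{i=1}^l(d_i-1)
\end{equation}
and, as $d\to\infty$,
\begin{equation}\label{eq: sharp}
\reg(\bb)\le\Big(1+O\Big(\frac{\log\log d}{\log d}\Big)\Big)\,ld,
\end{equation}
with an absolute implied constant. The same bounds hold for a family of ideals built from arbitrary linear ideals by sums and products.

A second application concerns unimodular hyperplane arrangements, where our covering theorem can be used without loss. For graphic arrangements it shows that every $(4p+2)$-edge-connected graph can be oriented so that indegree and outdegree agree modulo $2p+1$ at each vertex. The best earlier bound known to us is $6p$ \cite{ltwz}, and $4p+1$ is not enough when $p\ge5$ \cite{hlwz}.

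The arrangement $B$ is of interest because the invariant ring is generated in degree at most $\reg(\bb)$ (see~\cite{derksen}). Derksen and Sidman proved that $\reg(\bb)\le|G|$ in \cite{ds1}. In \cite{ds2} they proposed to get better degree bounds from the geometry of $B$, recalled Schmid's conjectured bound $1+\sum(d_i-1)$ \cite{schmid}, and showed that $\reg(\bb)\le l+1$ for $(\Z/2\Z)^l$. Schmid's bound is known to fail in general, even for $(\Z/d\Z)^l$ \cite{ggwz}. By \eqref{eq: sharp} it is asymptotically correct for these groups, in every rank and for all syzygies of $B$. We compare this with earlier degree bounds in \S\ref{4.1}. We do not treat nonabelian groups, and we have not optimized the constant in \eqref{eq: general}.

Our method comes from the study of Fujita's conjecture, in which an isolated log canonical center produces a section of a line bundle (see \cite{angehrn-siu,kawamata}, and \cite{han,openai} for recent work). On a toric variety a section yields a lattice point. To find centers we minimize a finite-dimensional form of the $H$-invariant of \cite{dervan-szekelyhidi,han-li}, using a convexity argument from \cite{xu-zhuang,blxz}. Translation invariance forces the center to be a subtorus, and this makes induction possible. A link between subset sums and lattice coverings was pointed out in \cite{lmp}. The passage from subset sums to regularity uses the approximations of \cite{ds2}.

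Background is collected in \S\ref{section:2}, and the covering theorems are proved in \S\ref{section:3}. We apply them to linear ideals and invariants in \S\ref{section:4} and to hyperplane arrangements in \S\ref{section:5}.

\section{Working with valuations and polymatroids}\label{section:2}

The varieties in \S\ref{section:2} and \S\ref{section:3} are complex. They serve only to prove statements about lattices, so this puts no restriction on $k$. Our reference for multiplier ideals $\J$ is \cite{lazarsfeld}.

Let $M$ be a lattice of rank $r$ and let $X_M=\spec\C[M]$ be the corresponding torus, with identity $1$. We write $t^u$ for the character of $u\in M$ and $t_1,\dots,t_r$ for the characters of a basis.

\begin{defin}
A \emph{valuation} is a real valuation $v$ of the function field of $X_M$, possibly trivial, which is zero on $\C^*$ and nonnegative on the local ring at $1$. Its \emph{log discrepancy} is
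$$a(v)=\sup\big\{v(f_1\cdots f_r)-v(\det(\partial f_i/\partial t_j))\big\}\in[0,\infty],$$
where $f_1,\dots,f_r$ range over algebraically independent rational functions.
\end{defin}

Characters have value zero, so $a(v)$ does not depend on the basis. Let $v'$ be the restriction of $v$ to $\C(t_1,\dots,t_{r-1})$. Choosing $f_1,\dots,f_{r-1}$ in this subfield gives
\begin{equation}\label{eq: derivative}
a(v)\ge a(v')+v(f)-v(\partial f/\partial t_r)
\end{equation}
whenever $\partial f/\partial t_r\ne0$. With $f=t_r$ we get $a(v)\ge a(v')$.

A \emph{divisor through $1$} is a prime divisor $F$ on a smooth variety $Y$, proper and birational over $X_M$, whose image contains $1$. The image is the \emph{center} of $F$. Put $a_F=1+\ord_F(K_{Y/X_M})$. A form $d\log f_1\wedge\cdots\wedge d\log f_r$ has at most a simple pole along $F$, so $a(\tau\ord_F)\le\tau a_F$ for $\tau\ge0$. In particular $a(\tau\ord_1)\le\tau r$, where $\ord_1$ is the order of vanishing at $1$.

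For a finite family $s=(s_j)$ of nonzero Laurent polynomials, let $L(s)$ be the set of real vectors $c\ge0$ such that
\begin{equation}\label{eq: lc}
\sum_jc_j\ord_F(s_j)\le a_F
\end{equation}
for all divisors $F$ through $1$. This means that $\sum c_j\dv(s_j)$ is log canonical near $1$. If equality holds in \eqref{eq: lc}, then $F$ is an \emph{lc place} for $c$ and its center is an \emph{lc center}. It is enough to impose \eqref{eq: lc} for finitely many $F$ on a log resolution. Hence $L(s)$ is a rational polyhedron which contains all small $c\ge0$. The lc places depend only on the smallest face containing $c$, so we can move $c$ to a nearby rational point without changing them.

\begin{lem}\label{lem: standard}
\begin{itemize}
\item[(a)] If each $s_j$ ranges over the nonzero elements of a fixed finite-dimensional space, then only finitely many polyhedra $L(s)$ occur.
\item[(b)] Let $c\in L(s)$. If $1$ is an isolated point of the intersection of one or more lc centers, then $\{1\}$ is an lc center.
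\end{itemize}
\end{lem}
\begin{proof}
For (a), take a log resolution of the universal family over a smooth irreducible locally closed set of parameters. Over a dense open subset it restricts to log resolutions of the fibers, which yield the same inequalities \eqref{eq: lc}. Now use Noetherian induction. Part (b) is a case of Proposition 1.5 in \cite{kawamata}, by which each component of an intersection of lc centers is an lc center.
\end{proof}

For $b\ge0$ we put $\sigma_s(b)=\sup\{\langle b,c\rangle\mid c\in L(s)\}\in[0,\infty]$. This function of $b$ is convex and lower semicontinuous. The next lemma shows that it measures the cost of prescribing orders of vanishing.

\begin{lem}\label{lem: cost}
We have $\sigma_s(b)=\inf\{a(v)\mid v(s_j)\ge b_j\text{ for all }j\}$. If $b\ne0$ and $\sigma_s(b)<\infty$, then there are valuations $v=\tau\ord_F$ with $v(s_j)\ge b_j$ for all $j$ and with $\tau a_F$ arbitrarily close to $\sigma_s(b)$.
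\end{lem}
\begin{proof}
Let $v$ be a valuation and let $Y$ be a log resolution of $\prod s_j$. Near a general point of the center of $v$ on $Y$ choose coordinates $z_1,\dots,z_r$ such that $K_{Y/X_M}$ and the divisors of the $s_j$ are supported on the divisors $F_i=\{z_i=0\}$, $i\le m$, all of which contain this center. Then $v(s_j)=\sum_{i\le m}v(z_i)\ord_{F_i}(s_j)$. Taking $f_i=z_i$ in the definition gives $a(v)\ge\sum_{i\le m}v(z_i)a_{F_i}$. So $\sum c_jv(s_j)\le a(v)$ for all $c\in L(s)$, and $\sigma_s(b)$ is at most the infimum.

For the remaining assertions we may assume that $b\ne0$ and $\sigma_s(b)<\infty$. After increasing the nonzero $b_j$ slightly we may assume that they are rational. Choose $q>0$ so that the numbers $q/b_j$ with $b_j\ne0$ are integers. Let $\mathfrak a$ be generated by the corresponding powers $s_j^{q/b_j}$, and put $\alpha=\sigma_s(b)/q$. The summation formula (Corollary 2 in \cite{jow-miller}) states that
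$$\J\big((\mathfrak a_1+\cdots+\mathfrak a_m)^\alpha\big)=\sum_{\lambda_1+\cdots+\lambda_m=\alpha}\J\big(\mathfrak a_1^{\lambda_1}\cdots\mathfrak a_m^{\lambda_m}\big).$$
Thus $\J(\mathfrak a^\alpha)$ is a sum of ideals $\J(\sum c_j\dv(s_j))$ with $\langle b,c\rangle=\sigma_s(b)$. None of these is trivial at $1$, since otherwise $(1+\epsilon)c\in L(s)$ for some $\epsilon>0$. Hence some divisor $F$ through $1$ has $a_F\le\alpha\ord_F(\mathfrak a)$. We take $\tau=q/\ord_F(\mathfrak a)$.
\end{proof}

A \emph{polymatroid} on a finite set $E$ is a monotone submodular real function $f$ on the subsets of $E$ with $f(\emptyset)=0$. For $z\in\R^E$ and $T\subseteq U\subseteq E$ we write
$$z(T)=\sum_{i\in T}z_i,\qquad f^U(T)=f(U)-f(U\setminus T).$$
Let $Q(f)$ be the set of $z\ge0$ with $z(T)\le f(T)$ for all $T$.

\begin{lem}[Edmonds \cite{edmonds}; see also Chapters 40 and 44 in \cite{schrijver}]\label{lem: edmonds}
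Let $f$ and $f'$ be polymatroids on $E$.
\begin{itemize}
\item[(a)] Every maximal element $z$ of $Q(f)$ has $z(E)=f(E)$.
\item[(b)] $Q(f+f')=Q(f)+Q(f')$.
\item[(c)] If $f$ is the rank function of a family of vectors, then $Q(f)$ is the convex hull of the indicator vectors of the independent sets.
\end{itemize}
\end{lem}

\section{Coverings}\label{section:3}

We now turn log canonical centers into coverings. Fix a subgroup $\Lambda\subseteq M$ of finite index.

\begin{defin}
A compact set $K\subseteq M_\R$ \emph{covers} a linear subspace $W$ if $K+\Lambda$ contains a translate of $W$.
\end{defin}

Coverings can be composed. Suppose that $K$ covers a rational subspace $W$ and that the image of $K'$ in $M_\R/W$ covers $W'/W$ with respect to the image of $\Lambda$. Then $K+K'$ covers $W'$.

Proposition~\ref{prop: nadel} is the source of all our coverings. In Theorem~\ref{thm: zonotope} we apply it to an explicit divisor, and in Theorem~\ref{thm: minimizer} to a divisor found by minimization. We write $\newt(f)$ for the Newton polytope of $f$.

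\begin{prop}\label{prop: nadel}
Let $f=(f_j)$ be nonzero elements of $\C[\Lambda]$ and let $c\in L(f)$. If $\{1\}\subseteq X_\Lambda$ is an lc center for $c$, then $K=\sum c_j\newt(f_j)$ covers $\Lambda_\R$.
\end{prop}
\begin{proof}
The condition $K+\Lambda=\Lambda_\R$ passes to limits, so we may assume that $c$ is rational. Let $F$ be an lc place with center $\{1\}$. Let $h$ be a general linear combination of $t_1-1,\dots,t_r-1$, where the $t_i$ come from a basis of $\Lambda$, and let $\Delta$ be the simplex $\newt(h)$. For small rational $\epsilon>0$ put
$$D=(1-\epsilon)\sum c_j\dv(f_j)+\epsilon a_F\dv(h).$$
We have $\ord_F(D)\ge a_F$, so $\J(D)$ is nontrivial at $1$. The first summand has trivial multiplier ideal near $1$, and $h$ moves in a linear system whose only base point is $1$. Since $\epsilon a_F<1$, Bertini's theorem shows that $1$ is an isolated zero of $\J(D)$.

Fix $y\in\Lambda_\Q$ and put $K'=(1-\epsilon)K+\epsilon(a_F+1)\Delta+y$. Let $Y\supseteq X_\Lambda$ be a smooth projective toric variety whose fan refines the normal fans of $\Delta$ and of all $\newt(f_j)$. To a rational polytope $P$ we attach the divisor $D_P=-\sum_\rho\min_P\langle\cdot,\rho\rangle\,Y_\rho$, where $\rho$ runs over the primitive ray generators. The closures in $Y$ of $\dv(f_j)$ and $\dv(h)$ are linearly equivalent to $D_{\newt(f_j)}$ and $D_\Delta$. Put
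$$N=\lceil D_{K'}\rceil,\qquad\Theta=\overline D+N-D_{K'}.$$
Then $\Theta$ is effective and $N-\Theta\sim_\Q\epsilon D_\Delta$ is nef and big. The Nadel vanishing theorem (Theorem 9.4.8 in \cite{lazarsfeld}) gives
$$H^1\big(Y,\mathcal O_Y(K_Y+N)\otimes\J(\Theta)\big)=0.$$
As $\J(\Theta)$ has an isolated zero, $K_Y+N=N-\sum Y_\rho$ has a nonzero section. So some $u\in\Lambda$ satisfies
$$\langle u,\rho\rangle\ge1-\big\lceil-\min\nolimits_{K'}\langle\cdot,\rho\rangle\big\rceil>\min\nolimits_{K'}\langle\cdot,\rho\rangle$$
for all $\rho$, which implies $u\in K'$. Letting $\epsilon\to0$ we see that $K+y$ meets $\Lambda$. The closed set $K+\Lambda$ therefore contains $\Lambda_\Q$.
\end{proof}

A \emph{fractional basis} of a finite family of vectors is a convex combination of indicator vectors of maximal independent subfamilies.

\begin{thm}\label{thm: zonotope}
Let $w$ be a fractional basis of a family of vectors $g_i\in\Lambda$. Then the zonotope $\sum w_i[0,g_i]$ covers the span of the $g_i$.
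\end{thm}
\begin{proof}
We may assume that the $g_i$ are nonzero and generate $\Lambda$, and that $\Lambda$ has rank $r>0$. Put $f_i=t^{g_i}-1$. If $I$ is a maximal independent set, then the $f_i$ with $i\in I$ are local coordinates at $1$, so the indicator vector of $I$ lies in $L(f)$. By convexity $w\in L(f)$. Since $\sum w_i\ord_1(f_i)=r$, the exceptional divisor of the blowup of $1$ is an lc place. Proposition~\ref{prop: nadel} now applies.
\end{proof}

Usually $\Lambda$ has too few short vectors for Theorem~\ref{thm: zonotope}, and binomials must be replaced by other polynomials. Call a Laurent polynomial \emph{homogeneous} if it is supported in one coset of $\Lambda$. For a nonempty finite set $P\subseteq M$ let $\C^P$ be the span of the $t^u$ with $u\in P$, and define
$$Z_P(v)=\min\Big\{\sum_je^{-v(s_j)}\ \Big|\ (s_j)\text{ is a homogeneous basis of }\C^P\Big\}.$$
Let $\F_v^\gamma\C^P$ be the span of the homogeneous elements of value at least $\gamma$. The minimum is attained by any homogeneous basis adapted to this filtration, and
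\begin{equation}\label{eq: integral}
Z_P(v)=\int_0^\infty e^{-\gamma}\codim(\F_v^\gamma\C^P)\,d\gamma.
\end{equation}
By treating the cosets of $\Lambda$ one at a time we also get
\begin{equation}\label{eq: upper}
Z_P(\tau\ord_1)\le[M:\Lambda]\sum_jh_je^{-\tau j},
\end{equation}
where the $h_j$ are the dimensions of the graded pieces of $\C^P$ for the filtration by $\ord_1$. For $\tau>0$ the last sum is at most $(1-e^{-\tau})^{-r}$, and it equals $(1+e^{-\tau})^r$ if $P=\{0,1\}^r$.

We say that $v$ is \emph{split} along a rational subspace $W$ if $v(f)$ is always the least value of the parts of $f$ supported in the cosets of $W$. Suppose that this holds and that $P$ is a union of $q$ translates of $P'$, no two of which meet the same coset of $W$. Then
\begin{equation}\label{eq: split}
Z_P(v)=qZ_{P'}(v).
\end{equation}

\begin{thm}\label{thm: minimizer}
Let $P_1,\dots,P_m\subseteq M$ be nonempty finite sets and let $\Pi\subseteq\R\times\R_{\ge0}^m$ be a nonempty polytope. Put
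$$H(v,\pi)=a(v)+\pi_0+\sum_{i=1}^m\pi_i\log Z_{P_i}(v),\qquad h=\inf_v\max_{\pi\in\Pi}H(v,\pi).$$
Then there are a rational subspace $W\subseteq M_\R$ and $\pi^*\in\Pi$ such that:
\begin{itemize}
\item[(a)] the infimum is unchanged if $v$ is required to be split along $W$;
\item[(b)] $H(v,\pi^*)\ge h$ for all $v$;
\item[(c)] $\sum_{i=1}^m\pi_i^*\conv(P_i)$ covers $W$.
\end{itemize}
\end{thm}
\begin{proof}
A \emph{weighted basis} $(s,b)$ consists of a homogeneous basis $(s_{ij})_j$ of each $\C^{P_i}$ and of numbers $b_{ij}\ge0$. It defines a filtration of each $\C^{P_i}$, whose piece of level $\gamma$ is spanned by the $s_{ij}$ with $b_{ij}\ge\gamma$. Put
$$\Phi_\pi(b)=\pi_0+\sum_i\pi_i\log\sum_je^{-b_{ij}},\qquad\Psi(s,b)=\sigma_s(b)+\max_{\pi\in\Pi}\Phi_\pi(b).$$
By Lemma~\ref{lem: cost}, the number $\sigma_s(b)$ depends only on the filtrations, and $\inf\Psi=h$. Two filtrations of a finite-dimensional space have a common adapted basis. Applying this to each coset of $\Lambda$, we can represent any two systems of filtrations as $(s,b)$ and $(s,b')$ with the same $s$.

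We first show that there is a distinguished minimizer. For each $i$ some $s_{ij}$ is nonzero at $1$, and then $b_{ij}=0$ whenever $\sigma_s(b)<\infty$. Hence $\Psi(s,b)\ge\epsilon\sum b_{ij}+\max_\Pi\pi_0$ for some $\epsilon>0$ depending on $L(s)$. By Lemma~\ref{lem: standard}(a) there are only finitely many functions $\sigma_s$. So $\Psi$ attains its minimum, and the minimizing vectors $b$ form a compact set. Call a minimizer \emph{optimal} if $\sum e^{-b_{ij}}$ is least among all minimizers. This sum is strictly convex in $b$, and $\Psi$ is convex in $b$. Taking the midpoint in a common basis shows that all optimal weighted bases define the same filtrations.

The torus $X_M$ acts on the spaces $\C^{P_i}$ by translation and preserves homogeneity. Let $N\subseteq X_M$ be the stabilizer of the optimal filtrations, and let $W$ be spanned by the characters that are trivial on the identity component of $N$. The filtrations are graded by the cosets of $W$ as well as by those of $\Lambda$. We can therefore choose an optimal $(s,b)$ in which $s_{ij}$ is a character times some $f_{ij}\in\C[\Lambda_0]$, where $\Lambda_0=\Lambda\cap W$. The projections $X_M\to X_{M\cap W}\to X_{\Lambda_0}$ are smooth and surjective, so $L(s)=L(f)$ may be computed on any of these three tori.

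Write $X_M=X_{M\cap W}\times X'$ for a torus $X'$. If $b\ne0$, apply Lemma~\ref{lem: cost} on $X_{M\cap W}$ and replace each divisor $F$ by $F\times X'$. The resulting valuations are split along $W$, which proves (a). If $b=0$ we use the trivial valuation.

Next consider the vectors $(y_0,\dots,y_m)$ that satisfy $y_0\ge\sigma_{s'}(b')$ and $y_i\ge\log\sum_je^{-b'_{ij}}$ for some weighted basis $(s',b')$. They form a convex set, again because of common bases. The minimax theorem for the function $y_0+\pi_0+\sum\pi_iy_i$ gives $\pi^*\in\Pi$ such that $\sigma_{s'}(b')+\Phi_{\pi^*}(b')\ge h$ for all $(s',b')$. This proves (b).

It follows that $b$ minimizes $\sigma_s+\Phi_{\pi^*}$. Let $c$ be minus the gradient of $\Phi_{\pi^*}$ at $b$, so that $c\ge0$ and $\sum_jc_{ij}=\pi_i^*$. Then
$$\sigma_s(b')\ge\sigma_s(b)+\langle c,b'-b\rangle\quad\text{for all }b'\ge0.$$
The choices $b'=0$ and $b'=2b$ give $\sigma_s(b)=\langle c,b\rangle$. The choice $b'=(\ord_F(s_{ij}))$ then shows that $c\in L(s)$. By linear programming duality there are divisors $F$ through $1\in X_{\Lambda_0}$ and numbers $\mu_F>0$ with
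$$\sum_F\mu_F\ord_F(f_{ij})\ge b_{ij}\ \text{ for all }i,j,\qquad\sum_F\mu_Fa_F=\sigma_s(b).$$
By complementary slackness these $F$ are lc places for $c$. Let $Y\subseteq X_{\Lambda_0}$ be the intersection of their centers, with $Y=X_{\Lambda_0}$ if there are none.

Suppose that $y\in X_M$ maps into $Y$, and let $s^y$ consist of the translates $s_{ij}(y\,\cdot)$. The corresponding translates of the $F$ are again divisors through $1$, so $\sigma_{s^y}(b)\le\sum\mu_Fa_F=\sigma_s(b)$. Thus $(s^y,b)$ is optimal and $y\in N$. The image of $N$ in $X_{\Lambda_0}$ is finite, so $Y$ is finite.

If $W=0$ then (c) is trivial. Otherwise $\{1\}$ is an lc center by Lemma~\ref{lem: standard}(b), and $\sum c_{ij}\newt(f_{ij})$ covers $W$ by Proposition~\ref{prop: nadel}. A translate of this polytope lies in $\sum\pi_i^*\conv(P_i)$.
\end{proof}

\section{The regularity of ideals indexed by an abelian group}\label{section:4}

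Conca and Herzog \cite{conca-herzog} showed that a product of $r$ linear ideals is $r$-regular. We consider sums of such products which are selected by an equation in a finite abelian group $\Gamma$, written additively. For a family $(g_i)$ in $\Gamma$ and a set $U$ of indices, let $\Sigma(U)=\sum_{i\in U}\{0,g_i\}$ be the set of subset sums and let $\Gamma_U$ be the subgroup that it generates.

\begin{defin}
Let $\Omega\subseteq\Gamma$, and for each $g\in\Omega$ let $I_g\subseteq S$ be an ideal generated by linear forms. For $A\subseteq\Gamma$ we put
$$J_A=\sum I_{g_1}\cdots I_{g_r},$$
where the sum is over all $r\ge0$ and all $g_1,\dots,g_r\in\Omega$ with $g_1+\cdots+g_r\in A$. A sequence $g_1,\dots,g_r$ is \emph{growing} if
$$\{0\}\subsetneq\Sigma(\{1\})\subsetneq\Sigma(\{1,2\})\subsetneq\cdots\subsetneq\Sigma(\{1,\dots,r\}).$$
We write $\ell(\Omega)$ for the greatest length of a growing sequence in $\Omega$.
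\end{defin}

\begin{example}
In $\Gamma=(\Z/2\Z)^l$ every $\Sigma(U)$ is a subgroup, so $\ell(\Gamma)=l$. If $\Omega$ is a basis and $A$ consists of the sum of its elements, then $J_A$ is a product of $l$ linear ideals.
\end{example}

\begin{prop}\label{prop: approx}
The ideal $J_A$ is $\ell(\Omega)$-regular.
\end{prop}
\begin{proof}
Corollary 3.7 in \cite{ds2} states the following for homogeneous ideals. If $I_iJ_i\subseteq J\subseteq J_i$ for all $i$, if $\sum I_i=\mm$, and if all $J_i$ are $(r-1)$-regular for some $r\ge2$, then $J$ is $r$-regular.

Let $r(A)$ be the greatest length of a sequence in $\Omega$ for which the sets $A-\Sigma(\{1,\dots,j\})$, $j\ge0$, increase strictly. Such a sequence is growing, so $r(A)\le\ell(\Omega)$. We prove by induction on $r(A)$ that $J_A$ is $r(A)$-regular, for all polynomial rings and all choices of the $I_g$.

If $A-g=A$, then any factor $I_g$ can be deleted from a product in the definition of $J_A$. So we may replace these $I_g$ by zero. If all $I_g$ are now zero, as happens when $r(A)=0$, then $J_A$ is $0$ or $S$. Otherwise we pass to the polynomial ring generated by the remaining linear forms, which does not change the regularity. Then $\sum I_g=\mm$, where the sum is over the $g$ with $A-g\ne A$. For these $g$ the set $A_g=A\cup(A-g)$ has $r(A_g)<r(A)$, and
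$$I_gJ_{A_g}\subseteq J_A\subseteq J_{A_g}.$$
If $r(A)=1$, then each $J_{A_g}$ is $0$ or $S$, so $J_A$ is $0$, $\mm$ or $S$. If $r(A)\ge2$ we apply the corollary quoted above.
\end{proof}

It remains to bound $\ell(\Gamma)$. We will show that a long sequence has a subsequence whose subset sums form a subgroup. We first allow real coefficients in place of $0$ and $1$, and we round them in Proposition~\ref{prop: round}.

Fix a positive integer $d$. A \emph{system} consists of lattices $dM\subseteq\Lambda\subseteq M$ and a finite family $(g_i)_{i\in E}$ in $M$. For $U\subseteq E$ let $W_U$ be the real span of the $g_i$ with $i\in U$, let $\rk(U)=\dim W_U$, and let $\Gamma_U\subseteq M/\Lambda$ be generated by their images. A \emph{size function} is a function on finite abelian groups of the form
$$R(\Gamma)=\sum_{m\ge1}\nu_m\log|m\Gamma|,$$
where the $\nu_m$ are nonnegative and almost all zero. We have
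\begin{equation}\label{eq: super}
R(\Gamma)\ge R(\Gamma')+R(\Gamma/\Gamma')
\end{equation}
for each subgroup $\Gamma'$, and $R(U):=R(\Gamma_U)$ is a polymatroid on $E$.

\begin{defin}
Let $\alpha>0$ and let $R$ be a size function. The pair $(\alpha,R)$ is \emph{sufficient} if for every system and every $w\in\R_{\ge0}^E$ with
$$w(E)>\alpha\rk(E)+R(E)$$
there is a nonempty $U\subseteq E$ such that $\sum_{i\in U}w_i[0,g_i]$ covers $W_U$.
\end{defin}

\begin{lem}\label{lem: start}
The pair $(\alpha,0)$ is sufficient for every $\alpha\ge d$.
\end{lem}
\begin{proof}
If some $g_i$ is zero we take $U=\{i\}$. Otherwise choose $U\ne\emptyset$ so that $\kappa=w(U)/\rk(U)$ is maximal. Then $\kappa>d$, and $w|_U/\kappa$ is a fractional basis of $U$ by Lemma~\ref{lem: edmonds}(c). Apply Theorem~\ref{thm: zonotope} to the vectors $dg_i$, $i\in U$.
\end{proof}

\begin{lem}\label{lem: finish}
Let $(\alpha,R)$ be sufficient. In a given system suppose that $K$ covers a rational subspace $W$, and let $\rk_W$ denote rank modulo $W$. If $U\subseteq E$ and $w\ge0$ satisfy
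$$w(T)>\alpha\rk_W^U(T)+R^U(T)\quad\text{for all nonempty }T\subseteq U,$$
then $K+\sum_{i\in U}w_i[0,g_i]$ covers $W+W_U$.
\end{lem}
\begin{proof}
Let $U'\subseteq U$ be maximal such that $K+\sum_{i\in U'}w_i[0,g_i]$ covers $W'=W+W_{U'}$. Suppose that $T=U\setminus U'$ is nonempty. The images of $M$, $\Lambda$ and $(g_i)_{i\in T}$ in $M_\R/W'$ form a system. Its vectors have rank $\rk_W^U(T)$, and the finite group that they generate is a quotient of $\Gamma_U/\Gamma_{U'}$. By \eqref{eq: super} and sufficiency, the zonotope of some nonempty subset of $T$ covers its span modulo $W'$. Composing the two coverings contradicts the choice of $U'$.
\end{proof}

The next proposition lowers the coefficient of the rank at the expense of the size function.

\begin{prop}\label{prop: step}
Let $(\alpha,R)$ be sufficient, let $m\ge1$ and $q\ge2$ be integers, and put
$$\theta=\frac{\alpha+m(q-1)}{\log q},\qquad R'(\Gamma)=R(\Gamma)+\theta\log|m\Gamma|.$$
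Then $(\theta\log4,R')$ is sufficient.
\end{prop}
\begin{proof}
Consider a system with $w(E)>\theta\log4\cdot\rk(E)+R'(E)$. We may assume that the $g_i$ generate $M$. We use \S\ref{section:3} for the lattice $mM$ and its subgroup $mM\cap\Lambda$, which has index $|m\Gamma_E|$. For $I\subseteq E$ put
$$P_I=\Big\{\sum_{i\in I}u_img_i\ \Big|\ u_i\in\{0,\dots,q-1\}\Big\}.$$
Let $\kappa=\theta\log q$. If $\pi$ is a probability distribution on the subsets of $E$, write $\overline\pi_i=\sum_{I\ni i}\pi_I$. An \emph{allocation} for a vector $y\in\R^E_{\ge0}$ is a pair $(\pi,z)$ with $z\in Q(R)$ and $\kappa\overline\pi+z\le y$. Define
$$h(y)=\inf_v\max_{(\pi,z)}\Big(\theta a(v)+z(E)+\theta\sum_I\pi_I\log Z_{P_I}(v)\Big),$$
where the maximum is over the allocations for $y$. The function $h$ is concave, being an infimum of concave functions, and $h(0)=0$. Taking $v=(\log2)\ord_1$ in \eqref{eq: upper} gives
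$$h(w)\le\theta\log4\cdot\rk(E)+R'(E)<w(E).$$
Choose a minimal $U\subseteq E$ with $h(w|_U)<w(U)$, where $w|_U$ is extended by zero, and replace $w$ by $w|_U$. Then $U\ne\emptyset$, and
\begin{equation}\label{eq: minimal}
h(w)-h(w|_{U\setminus T})<w(T)\quad\text{for all nonempty }T\subseteq U.
\end{equation}
Theorem~\ref{thm: minimizer}, applied to $h(w)/\theta$, provides a subspace $W$ and an allocation $(\pi,z)$ for $w$.

Put $f=\kappa\rk_W+R$. We claim that
\begin{equation}\label{eq: dense}
w(T)>f^U(T)\quad\text{for all nonempty }T\subseteq U.
\end{equation}
If not, the minimum of $w(T)-f^U(T)$ over all $T\subseteq U$ is attained by a nonempty set $T$. Comparing $T$ with $T\setminus T'$ we find
$$w(T')\le f((U\setminus T)\cup T')-f(U\setminus T)\quad\text{for all }T'\subseteq T.$$
By Lemma~\ref{lem: edmonds}(b) and (c) we can write $w|_T=\kappa\overline{\pi'}+z'$. Here $\pi'$ is supported on sets $I'\subseteq T$ that are independent modulo $W+W_{U\setminus T}$, and $z'\ge0$ satisfies $z'(T')\le R((U\setminus T)\cup T')-R(U\setminus T)$ for all $T'\subseteq T$.

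Let $(\pi'',z'')$ be any allocation for $w|_{U\setminus T}$. Draw $I'$ from $\pi'$ and $I''$ from $\pi''$ independently. Submodularity gives $z'+z''\in Q(R)$, so the distribution of $I'\cup I''$ and the vector $z'+z''$ form an allocation for $w$. If $v$ is split along $W$, then $Z_{P_{I'\cup I''}}(v)=q^{|I'|}Z_{P_{I''}}(v)$ by \eqref{eq: split}. So the expression in the definition of $h$ increases by $\kappa\overline{\pi'}(T)+z'(T)=w(T)$. By Theorem~\ref{thm: minimizer}(a) we get $h(w)\ge h(w|_{U\setminus T})+w(T)$. This contradicts \eqref{eq: minimal} and proves the claim.

We also have $z(U)=R(U)$. Otherwise Lemma~\ref{lem: edmonds}(a) gives $i\in U$ and $\epsilon>0$ with $z+\epsilon e_i\in Q(R)$, where $e_i$ is the unit vector. Then $h(w+\epsilon e_i)\ge h(w)+\epsilon$ by Theorem~\ref{thm: minimizer}(b). Concavity yields $h(w)-h(w-w_ie_i)\ge w_i$, which again contradicts \eqref{eq: minimal}. It follows that $z(T)\ge R^U(T)$ for all $T\subseteq U$.

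By Theorem~\ref{thm: minimizer}(c) the zonotope $K=\sum m(q-1)\overline\pi_i[0,g_i]$ covers $W$. Since $m(q-1)=\kappa-\alpha$, the unused weights satisfy
$$w':=w-m(q-1)\overline\pi\ge\frac\alpha\kappa w+\Big(1-\frac\alpha\kappa\Big)z.$$
Together with \eqref{eq: dense} this gives $w'(T)>\alpha\rk_W^U(T)+R^U(T)$ for all nonempty $T\subseteq U$. By Lemma~\ref{lem: finish}, the set $K+\sum w_i'[0,g_i]=\sum w_i[0,g_i]$ covers $W_U$.
\end{proof}

For the rounding we use that a cube of side less than $3$ with center $(\frac12,\dots,\frac12)$ contains no integer points other than $0,1$-vectors.

\begin{prop}\label{prop: round}
Let $(\alpha,R)$ be sufficient and let $0<\epsilon\le\frac12$. Let $(g_i)_{i\in E}$ be a family in a finite abelian group $\Gamma$ with $d\Gamma=0$. If
$$(1-\epsilon)|E|>R(\Gamma)+13\epsilon^{-2}\alpha\log|\Gamma|,$$
then $\Sigma(U)=\Gamma_U$ for some nonempty $U\subseteq E$.
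\end{prop}
\begin{proof}
Put $\lambda=2+\epsilon$ and
$$\mu=\min_{\tau\ge0}\big(\tau/\lambda+\log(1+e^{-\tau})\big),\qquad\eta=\log2-\mu.$$
The minimum occurs at $\tau=\log(\lambda-1)$, and $\mu$ is the entropy of the distribution $(1/\lambda,1-1/\lambda)$. Therefore $\eta\ge2(1/2-1/\lambda)^2\ge\epsilon^2/13$. Choose $\omega<1-\epsilon$ with $\omega|E|>R(\Gamma)+(\alpha/\eta)\log|\Gamma|$.

For $U\subseteq E$ consider the lattice $\Z^U$ and the kernel $\Lambda_U$ of the map $e_i\mapsto g_i$. For valuations on the corresponding torus put
$$H_U(v)=a(v)/\lambda+\log Z_{\{0,1\}^U}(v)-\mu|U|,\qquad h(U)=\inf_vH_U(v).$$
We have $h(\emptyset)=0$, and \eqref{eq: upper} gives $h(E)\le\log|\Gamma|$. So there is a minimal $U$ with
$$(\alpha/\eta)h(U)+R(U)<\omega|U|,$$
and it is nonempty. Apply Theorem~\ref{thm: minimizer} to $\lambda H_U$, with $\Pi$ a single point. We obtain a subspace $W\subseteq\R^U$ which is covered by $[0,\lambda]^U$. We will show that
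\begin{equation}\label{eq: chain}
h(U)-h(U\setminus T)\ge\eta\rk_W^U(T)\quad\text{for all }T\subseteq U,
\end{equation}
where $\rk_W$ refers to the unit vectors.

Let $v$ be split along $W$ with $a(v)<\infty$. For $U'\subseteq U$ let $v_{U'}$ be its restriction to the variables in $U'$. Suppose that $U''=U'\cup\{i\}$ with $i\in U\setminus U'$. Put $P'=\{0,1\}^{U'}$, $P''=\{0,1\}^{U''}$ and $\tau=a(v_{U''})-a(v_{U'})\ge0$. The operator $\partial/\partial t_i$ preserves homogeneity, so by \eqref{eq: derivative} it gives an exact sequence
$$0\longrightarrow\F_v^\gamma\C^{P'}\longrightarrow\F_v^\gamma\C^{P''}\longrightarrow\F_v^{\gamma-\tau}\C^{P'}.$$
Now \eqref{eq: integral} shows that $Z_{P''}(v)\ge(1+e^{-\tau})Z_{P'}(v)$. By the definition of $\mu$ we get $H_{U''}(v_{U''})\ge H_{U'}(v_{U'})$. If $e_i\notin W+\R^{U'}$, then $Z_{P''}(v)=2Z_{P'}(v)$ by \eqref{eq: split}, and the increase is at least $\eta$. When the elements of $T$ are added to $U\setminus T$ one by one, this second case occurs $\rk_W^U(T)$ times. With Theorem~\ref{thm: minimizer}(a) this proves \eqref{eq: chain}.

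By \eqref{eq: chain} and the minimality of $U$ we have $\omega|T|>\alpha\rk_W^U(T)+R^U(T)$ for all nonempty $T\subseteq U$. Lemma~\ref{lem: finish} shows that $[0,\lambda+\omega]^U+\Lambda_U=\R^U$. Since $\lambda+\omega<3$, every coset of $\Lambda_U$ in $\Z^U$ contains a $0,1$-vector.
\end{proof}

\begin{thm}\label{thm: growing}
Let $\Gamma$ have invariant factors $1<d_1\mid\cdots\mid d_l=d$. Then
\begin{itemize}
\item[(a)] $\ell(\Gamma)\le14000\sum_{i=1}^l(d_i-1)$;
\item[(b)] $\ell(\Gamma)\le\big(1+O(\log\log d/\log d)\big)\,d\log_d|\Gamma|$ as $d\to\infty$, with an absolute implied constant.
\end{itemize}
These numbers also bound the regularity of every ideal $J_A$.
\end{thm}
\begin{proof}
Let $(\alpha,R)$ and $\epsilon$ be as in Proposition~\ref{prop: round}, and consider the size functions
$$R_1=\frac{R+13\epsilon^{-2}\alpha\log|\cdot|}{1-\epsilon},\qquad R_2=R_1+\log_2|\cdot|.$$
We first show that $\ell(\Gamma)\le R_2(\Gamma)$. Given a longer sequence, choose a minimal set $C$ of indices with $|C|>R_2(C)$, and let $e$ be its largest element. Let $U\subseteq C\setminus\{e\}$ be maximal with $\Sigma(U)=\Gamma_U$. We have $|U|\le R_2(U)$. If $\Gamma_U\ne\Gamma_C$, then \eqref{eq: super} gives
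$$|C|-|U|-1>R_2(\Gamma_C/\Gamma_U)-1\ge R_1(\Gamma_C/\Gamma_U).$$
Proposition~\ref{prop: round}, applied in $\Gamma_C/\Gamma_U$ to the remaining elements of $C\setminus\{e\}$, would then enlarge $U$. So $g_e\in\Gamma_U$. But $\Sigma(\{1,\dots,e-1\})$ is a union of cosets of $\Sigma(U)=\Gamma_U$, and therefore the sequence is not growing.

For (a) we start with the pair $(\alpha,0)$, where $\alpha\ge\max\{d,256\}$ is a power of $2$. As long as $\alpha\ge256$, let $m$ be the largest of $1,d_1,\dots,d_l$ with $m\le\alpha/256$, and let $q=\lfloor\alpha/m\rfloor+1$. In Proposition~\ref{prop: step} we have $\theta\le2\alpha/\log(\alpha/m)$, so $\theta\log4\le\alpha/2$ and we may replace $\alpha$ by $\alpha/2$. This increases $R(\Gamma)$ by
$$\theta\sum_{d_i>m}\log\frac{d_i}m\le\sum_{d_i>\alpha/256}2\alpha\Big(1+\frac18\max\Big\{0,\log_2\frac{d_i}\alpha\Big\}\Big).$$
Summed over all powers $\alpha$ of $2$, the terms belonging to $d_i$ contribute at most $1024d_i+d_i$. We arrive at a sufficient pair $(128,R)$ with $R(\Gamma)\le1025\sum d_i$. For $\epsilon=\frac12$ we get
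$$R_2(\Gamma)\le2050\sum d_i+13312\log|\Gamma|+\log_2|\Gamma|.$$
Since $d_i\le2(d_i-1)$ and $\log_2d_i\le d_i-1$, this proves (a).

For (b) put $L=\log d$ and start with $(d,0)$. We apply Proposition~\ref{prop: step} four times with $m=1$, first with $q=\lceil d/L\rceil$ and then with $q=\lceil\sqrt d\,\rceil$. The four values of $\theta$ are
$$\theta_1=\frac dL\Big(1+O\Big(\frac{\log L}L\Big)\Big),\qquad\theta_j=O(d/L^j)\quad(j=2,3,4).$$
The resulting pair has $\alpha=O(d/L^4)$ and $R=(\theta_1+\cdots+\theta_4)\log|\cdot|$. Taking $\epsilon=1/L$ gives (b). The last assertion follows from Proposition~\ref{prop: approx}.
\end{proof}

\subsection{Invariants of finite abelian groups}\label{4.1}

We return to $G$, $V$ and $\bb$. Let $\beta(k[V]^G)$ be the largest degree of a minimal generator of the invariant ring. Derksen showed that $\beta(k[V]^G)$ is at most the largest degree of a minimal generator of $\bb$ (see \cite{derksen} and \S4.1 in \cite{ds2}). In particular $\beta(k[V]^G)\le\reg(\bb)$.

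The maximum of $\beta(k[V]^G)$ over all $V$ is the Davenport constant $D(G)$, the greatest length of a minimal zero-sum sequence in $G$. Schmid's conjecture is the equality $D(G)=1+\sum(d_i-1)$. It holds for $p$-groups and in rank two \cite{olson}, and for $(\Z/d\Z)^3$ \cite{prt}. In general the difference between the two sides is unbounded (see \cite{liu}), even in any fixed rank $l\ge5$ \cite{wang}.

For $G=(\Z/d\Z)^l$ with $l$ fixed, Girard proved that $D(G)\sim ld$ \cite{girard}. Gao, Geroldinger, Wang and Zeng showed that the equality holds when $d$ is large in terms of $l$, and that it can fail when $l$ is large in terms of $d$ \cite{ggwz}. The classical bound that is uniform in the rank is $D(G)\le d(1+\log(|G|/d))$ \cite{ebk}, which has order $ld\log d$. All of these results concern generators only. For the regularity of $\bb$ we know of no earlier general bound other than $|G|$.

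\begin{thm}\label{thm: main}
The bounds \eqref{eq: general} and \eqref{eq: sharp} hold for every representation $V$ of $G$. If $k$ contains the $d$-th roots of unity, then some $V$ has $\reg(\bb)\ge1+\sum(d_i-1)$.
\end{thm}
\begin{proof}
After extending $k$ we may assume that $x_i(g\cdot v)=\chi_i(g)x_i(v)$, where the $\chi_i$ lie in the character group $\Gamma\cong G$. Restriction to the graphs embeds $k[V\times V]/\bb$ in the ring of functions from $G$ to $S$, which is $S\otimes k[\Gamma]$. The coordinates $x_i$ and $y_i$ of the two factors go to $x_i\otimes1$ and $x_i\otimes\chi_i$. With $I_\chi=(x_i\mid\chi_i=\chi)$ we obtain an isomorphism of graded $S$-modules
$$k[V\times V]/\bb\cong\bigoplus_{\chi\in\Gamma}J_{\{\chi\}}.$$
This module is finite over $S$, so its local cohomology and its regularity are the same over $S$ as over $k[V\times V]$. Hence
\begin{equation}\label{eq: regb}
\reg(\bb)=1+\max_\chi\reg(J_{\{\chi\}})\le1+\ell(\{\chi_1,\dots,\chi_n\}).
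\end{equation}
The upper bounds follow from Theorem~\ref{thm: growing}, since $|\Gamma|\le d^l$. For the lower bound let $n=l$ and let the $\chi_i$ generate the cyclic factors of $\Gamma$. For $\chi=-\sum\chi_i$ the ideal $J_{\{\chi\}}$ is generated by $\prod x_i^{d_i-1}$.
\end{proof}

Since $D(G)\ge1+\sum(d_i-1)$, we conclude:

\begin{cor}
The ratio $D((\Z/d\Z)^l)/ld$ tends to $1$ as $d\to\infty$, uniformly in $l$.
\end{cor}

\section{Unimodular hyperplane arrangements}\label{section:5}

The error term in \eqref{eq: sharp} comes from Propositions~\ref{prop: step} and~\ref{prop: round}. For a unimodular arrangement neither is needed. We recall the definitions in \S\ref{5.1} and give the consequences of Theorem~\ref{thm: zonotope} in \S\ref{5.2}.

\subsection{Unimodular arrangements: basic facts}\label{5.1}

Let $(g_i)_{i\in E}$ be a finite family that generates a lattice $M$. Its nonzero members are linear forms which define a hyperplane arrangement in the dual of $M_\R$.

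\begin{defin}
The family is \emph{unimodular} if every maximal independent subfamily is a $\Z$-basis of $M$.
\end{defin}

A family obtained from a unimodular one by deleting or repeating vectors is unimodular in the lattice that it generates. Moreover, every point $u\in M$ of the zonotope $\sum[0,g_i]$ is a subset sum. Indeed, take a vertex $y$ of the polytope $\{y\in[0,1]^E\mid\sum y_ig_i=u\}$. The $g_i$ with $0<y_i<1$ are independent, so they are part of a $\Z$-basis, and this forces $y$ to be integral.

\begin{example}\label{ex: graph}
Consider a connected directed graph, possibly with multiple edges. To an edge $i$ from $a$ to $b$ attach the vector $g_i=e_a-e_b$. These vectors generate the lattice $M$ of integer vectors with coordinate sum zero, and they define the graphic arrangement. The maximal independent sets are the spanning trees, and the family is unimodular.
\end{example}

\subsection{Regularity and circular flows}\label{5.2}

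The additive basis conjecture of \cite{jlpt}, in the strong form of \cite{alm}, says that every vector of $(\Z/p\Z)^l$, $p$ prime, is a subset sum of the union of any $p$ bases. For unimodular families this holds with every modulus.

\begin{thm}\label{thm: unimodular}
Suppose that a unimodular family generating $M$ has a fractional basis $w$ with $w_i\le1/d$ for all $i$. Then every coset of $dM$ contains a subset sum. In particular this holds if the family contains $d$ disjoint bases.
\end{thm}
\begin{proof}
Apply Theorem~\ref{thm: zonotope} to $\Lambda=dM$ and the vectors $dg_i$. We find that $\sum[0,g_i]+dM=M_\R$. So each coset of $dM$ in $M$ has a point in $\sum[0,g_i]$, and this point is a subset sum.
\end{proof}

\begin{cor}\label{cor: unimodular}
Let $G=(\Z/d\Z)^l$. If the weights of $V$ are the reductions modulo $d$ of a unimodular family of vectors in $\Z^l$, then $\reg(\bb)\le ld+1$.
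\end{cor}
\begin{proof}
By \eqref{eq: regb} we need to show that no sequence of more than $ld$ weights is growing. Lift such a sequence to the given family. Choose a minimal set $C$ of indices with $|C|>d\rk(C)$, let $e$ be its largest element, and put $U=C\setminus\{e\}$. By minimality $|U|=d\rk(U)=d\rk(C)$, and the constant vector $1/d$ is a fractional basis of $U$ by Lemma~\ref{lem: edmonds}(c). The families $U$ and $C$ generate the same lattice. Theorem~\ref{thm: unimodular} gives $\Sigma(U)=\Gamma_C$, so the term with index $e$ adds no new subset sum.
\end{proof}

We do not know whether Corollary~\ref{cor: unimodular} holds for all $V$.

A \emph{modulo $2p+1$ orientation} of a graph is an orientation in which outdegree minus indegree is divisible by $2p+1$ at every vertex. Having one is equivalent to having a circular $(2+1/p)$-flow. Jaeger conjectured that $4p$-edge-connectivity is sufficient \cite{jaeger}. Thomassen proved that a bound depending only on $p$ exists \cite{thomassen}, and Lov\'asz, Thomassen, Wu and Zhang lowered it to $6p$ \cite{ltwz}. Han, Li, Wu and Zhang disproved the conjecture, and for every $p\ge5$ they found $(4p+1)$-edge-connected graphs without such an orientation \cite{hlwz}. The next theorem is therefore best possible for all $p\ge5$.

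\begin{thm}\label{thm: flows}
Let $p\ge1$. Every graph with $2p+1$ edge-disjoint spanning trees has a modulo $2p+1$ orientation. In particular, every $(4p+2)$-edge-connected graph has one.
\end{thm}
\begin{proof}
Put $d=2p+1$, orient the graph arbitrarily, and use the notation of Example~\ref{ex: graph}. The vector $u=\sum g_i$ records outdegree minus indegree. By Theorem~\ref{thm: unimodular} there is a set $T$ of edges with
$$\sum_{i\in T}g_i\equiv(p+1)u\pmod{dM}.$$
Reversing the edges in $T$ replaces $u$ by $u-2\sum_{i\in T}g_i\in dM$. For the second statement, a $2d$-edge-connected graph has $d$ edge-disjoint spanning trees by the theorem of Nash-Williams and Tutte (see Chapter 51 in \cite{schrijver}).
\end{proof}

\end{document}
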